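\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbf C}
\newcommand{\rr}{\mathbf R}
\newcommand{\pd}{\partial}
\newcommand{\var}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\dist}{\operatorname{dist}}

\title[Variable exhaustions of a fixed Stein domain]{Variable pseudoconvex exhaustions of a fixed Stein domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study strictly plurisubharmonic functions that depend on parameters, on a Stein domain whose complex structure is kept fixed. Every finite-dimensional family of Weinstein homotopies issuing from the domain is realized by such functions, up to diffeotopy and reparametrization of their values. This proves the Serre fibration conjecture of Cieliebak and Eliashberg. It follows that the weak homotopy type of the space of strictly plurisubharmonic Morse functions is a deformation invariant of a Stein domain.
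\end{abstract}

\maketitle

\section{Introduction}

A strictly plurisubharmonic function exhausts a Stein domain by strictly pseudoconvex subdomains. This paper asks which deformations of such an exhaustion can be carried out while the complex structure stays fixed.

We begin with notation. Let $W$ be a compact connected $2n$-manifold with non-empty boundary, and let $\DD$ be the identity component of its diffeomorphism group. Let $\FF$ be the space of smooth functions having $\pd W$ as their regular maximal level set. All spaces carry the $C^\infty$ topology. A \emph{reparametrization} is a smooth function $\alpha\colon\rr\to\rr$ with $\alpha'>0$. For an almost complex structure $I$ and a function $\var$, put
\begin{gather*}
\lambda(I,\var)=-d\var\circ I,\qquad \LL\var(X)=d\lambda(I,\var)(X,IX),\\
\pd\var(X)=d\var(X)-i\,d\var(IX).
\end{gather*}
We call $\var$ \emph{$I$-convex} if $\LL\var(X)>0$ for all $X\ne0$, and \emph{$I$-pseudoconvex} if this holds for all $X\neq0$ with $\pd\var(X)=0$.

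A function is \emph{generalized Morse} if at each critical point the Hessian is either nondegenerate, or has a one-dimensional kernel on which the third derivative is non-zero. A \emph{Weinstein structure} is a pair $(\lambda,\var)$, where $\var\in\FF$ is generalized Morse, $d\lambda$ is symplectic, and the vector field $V$ defined by $\iota_Vd\lambda=\lambda$ satisfies
\begin{equation}\label{lyap}
d\var(V)\geq c\,(|V|^2+|d\var|^2)\quad\text{for some } c>0.
\end{equation}
Let $\WW$ be the space of these pairs and $\WW(\var)$ its fiber over $\var$. This fiber is unchanged by reparametrization, and it contains $\lambda(I,\var)$ when $\var$ is $I$-convex.

Fix an almost complex structure $J$ on $W$. Let $\mathcal P_J$ be the space of all $(h,\alpha,\var,\gamma)$, where $h\in\DD$, $\alpha$ is a reparametrization, $\alpha\circ\var$ is $h^*J$-convex, and $\gamma\colon[0,1]\to\WW(\var)$ is a path with $\gamma(0)=\lambda(h^*J,\alpha\circ\var)$. Our main result is the following.

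\begin{thm}\label{main}
The map $\mathcal P_J\to\WW$, $(h,\alpha,\var,\gamma)\mapsto(\gamma(1),\var)$, is a Serre fibration.
\end{thm}

When $(W,J)$ is a Stein domain, this is Conjecture~1.3 of Cieliebak and Eliashberg \cite{CE}. As in the deformation theorems of that book, a function is regarded as given up to reparametrization. The entry $\alpha$ makes this convention explicit, and we claim nothing about the variant in which $\alpha$ must be the identity.

We derive Theorem~\ref{main} from a statement that allows arbitrary isolated singularities. Let $A(\var)$ be the space of almost complex structures for which $\var$ is pseudoconvex, and let $\mathcal A=\{(I,\var)\colon \var\in\FF,\ I\in A(\var)\}$. Let $\mathcal Q_J$ be the space of all $(h,\var,\gamma)$, where $h\in\DD$ and $\gamma$ is a path in $A(\var)$ with $\gamma(0)=h^*J$.

\begin{thm}\label{almost}
The map $\mathcal Q_J\to\mathcal A$, $(h,\var,\gamma)\mapsto(\gamma(1),\var)$, is a Serre fibration over the set of pairs whose function has isolated critical points.
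\end{thm}

\begin{cor}\label{inv}
Let $J_t$, $0\le t\le1$, be a path of almost complex structures, each admitting a convex function in $\FF$. Let $\mathcal G\subset\FF$ be a set of generalized Morse functions invariant under $\DD$ and under reparametrization. Then the space of $J_0$-convex functions in $\mathcal G$ and the space of $J_1$-convex functions in $\mathcal G$ are weakly homotopy equivalent.
\end{cor}

\begin{exmp}
Let $D^t$ be a smooth family of bounded strictly pseudoconvex domains in $\cc^n$, and fix $N$. Consider the Morse functions on $\overline{D^t}$ that are strictly plurisubharmonic, constant on the boundary, and have exactly $N$ critical points, all in $D^t$. The weak homotopy type of this space does not depend on $t$.
\end{exmp}

We now turn to earlier work. Eliashberg \cite{El} constructed Stein structures by surrounding totally real discs with strictly pseudoconvex hypersurfaces. Cieliebak and Eliashberg proved that a single Weinstein homotopy can be realized with a fixed complex structure \cite[Theorem~1.1(b)]{CE}. This is the path lifting case of Theorem~\ref{main}, and as far as we know it was the best result available. Their proof treats births, deaths and the other elementary homotopies one at a time. They also observe that their Conjecture~1.3, together with their Theorem~1.2, implies their Conjecture~1.4. The latter compares spaces in which the complex structure is free to vary, and it is not our subject here. More recently, Cieliebak \cite{Ci} introduced a tensorial notion of gradient-like vector field and used it to lift deformations of the function to Weinstein structures for a short time.

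The difficulty lies in the length of that time. Convexity is an open condition, so a given $h^*J$ serves all functions near $\var$, but the neighborhood depends on $h$, over which there is no control. We overcome this with a scheme that resembles one in the work of Gong and Kim \cite{GK} on the $\bar\pd$-equation for variable domains. They first gain room by Grauert bumps, after which one frozen domain serves all nearby parameters. In their approximation theorem, moreover, the size of each step is independent of the function being approximated. Here we gain room by thin bumps along totally real discs of a fixed size. After that, one complex structure serves a whole neighborhood of functions, and this neighborhood is independent of $h$. No case distinction among singularities is needed. We use the idea of a uniform step size from \cite{GK} but none of its theorems, and the integrability of $J$ plays no role. Non-compact manifolds are not treated.

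Here is the plan of the paper. Section~2 collects elementary tools. Section~3 puts the functions in normal form and reduces Theorem~\ref{almost} to a local statement. In Section~4 we freeze the complex structure along totally real discs. Section~5 constructs the bumps and proves Theorem~\ref{almost} and Corollary~\ref{inv}. Theorem~\ref{main} is proved in Section~6.

\section{Levi forms and lifting properties}

This section fixes conventions and records three simple lemmas. Parameters range over compact cubes and are often suppressed. All objects depend continuously on them, and all constants are uniform. The \emph{critical set} of a family $\var_v$ is the compact set $Z=\{(v,z)\colon d\var_v(z)=0\}$. The words ``near $Z$'' refer to a neighborhood in this total space.

We have
\begin{gather*}
\LL(\alpha\circ\var)=\alpha'\LL\var+\alpha''|\pd\var|^2,\\
\LL(\var\psi)=\var\LL\psi+\psi\LL\var+2\operatorname{Re}(\pd\var\,\overline{\pd\psi}).
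\end{gather*}
In a chart, if $H$ is the Hessian of $\var$ and $I$ is bounded, then
\begin{equation}\label{levi}
\LL\var(X)=H(X,X)+H(IX,IX)+O(|d\var|\,|\nabla I|\,|X|^2).
\end{equation}
By compactness, $\var$ is pseudoconvex if and only if
\begin{equation}\label{pc}
\LL\var(X)+C|\pd\var(X)|^2\geq c|X|^2
\end{equation}
for some $C,c>0$. Thus pseudoconvexity is an open condition, it is invariant under reparametrization, and it implies that $e^{C\var}$ is convex for large $C$.

For an endomorphism $T$ without real eigenvalues, let $j(T)$ be the complex structure that acts as $\pm i$ on the spectral subspaces of the upper and lower half-planes. The map $j$ is a smooth retraction onto complex structures. We use it to join nearby structures by \emph{short paths} $j((1-t)I+tI')$, and to smooth paths.

Fix a smooth $\chi\colon\rr\to[0,1]$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $\e>0$, set $\chi_\e(\varrho)=\chi(\log\varrho/\log\e)$. This cut-off equals $1$ for $\varrho\leq\e^2$ and $0$ for $\varrho\geq\e$, and
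\begin{equation}\label{log}
\varrho|\chi_\e'|+\varrho^2|\chi_\e''|\leq C/|\log\e|.
\end{equation}

The first lemma is Moser's argument.

\begin{lemma}\label{moser}
Let $\psi_s\in\FF$ depend smoothly on $s\in[0,1]$, with $\pd_s\psi_s=0$ on $\pd W$. Suppose that near the critical set $\pd_s\psi_s=-d\psi_s(V_s)$ for a smooth vector field $V_s$. Then there is an isotopy $e_s\in\DD$ with $e_0=\mathrm{id}$ and $\psi_s\circ e_s=\psi_0$. If $\pd_s\psi_s=0$ near the critical set, we may take $e_s$ to fix every point where $\psi_s$ is independent of $s$.
\end{lemma}

\begin{proof}
Away from the critical set take $V_s=-\pd_s\psi_s\,\nabla\psi_s/|\nabla\psi_s|^2$. Patch by a partition of unity and integrate.
\end{proof}

Fix a smooth convex $\mu$ with $\mu(t)=0$ for $t\le-1$ and $\mu(t)=t$ for $t\geq1$, such that $\mu''$ is even and non-increasing on $[0,\infty)$. Then $\mu'(1-\mu')\leq\mu''$. Define the regularized maximum
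$$M_\eta(F,G)=G+\eta\mu((F-G)/\eta).$$

\begin{lemma}\label{max}
If $F$ and $G$ satisfy \eqref{pc} and $\eta\leq1/C$, then $M_\eta(F,G)$ is pseudoconvex.
\end{lemma}

\begin{proof}
Let $\pd M_\eta(X)=0$ and $D=\pd(F-G)(X)$. Then $\pd F(X)=(1-\mu')D$ and $\pd G(X)=-\mu'D$. Hence
$$\LL M_\eta(X)\geq c|X|^2+\bigl(\eta^{-1}\mu''-C\mu'(1-\mu')\bigr)|D|^2\geq c|X|^2.\qedhere$$
\end{proof}

A map $E\to B$ is a \emph{microfibration} if, for every homotopy of a cube in $B$, each lift of its initial map extends for a short time. A homotopy in $E$ is \emph{vertical} if its projection to $B$ is constant. Criteria related to the next lemma appear in \cite{We} and \cite{Ra}.

\begin{lemma}\label{lift}
Let $E\to B$ be a microfibration. Suppose that for every cube $Y$ and every $b\colon Y\times[0,1]\to B$, each lift of $b(\cdot,0)$ is vertically homotopic to one that extends to a lift of $b$. Then $E\to B$ is a Serre fibration.
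\end{lemma}

\begin{proof}
Let $\Lambda=\{r=0\}\cup\{s=1\}$ in the unit square. The vertical homotopy and the extension together lift $(v,s,r)\mapsto b(v,r)$ on $Y\times\Lambda$. There is a homeomorphism of the square onto $\Lambda\times[0,1]$ taking $\Lambda$ to $\Lambda\times\{0\}$. So the lift extends to a neighborhood of $Y\times\Lambda$, which contains $\{r\leq\e\}$ for some $\e>0$. Restrict it to $s=\min(r/\e,1)$.
\end{proof}

\section{Normal forms for variable functions}

Being a Serre fibration is a local property on the base. We therefore fix $(I_0,\var_0)\in\mathcal A$, where $\var_0$ has isolated critical points, and describe a neighborhood of this pair.

\begin{lemma}\label{chart}
Around each critical point of $\var_0$ there are coordinates $z=(x+iy,w)\in\cc^k\times\cc^{n-k}$ with the following properties. Write $\nu=(iy,w)$ and $T=\{|x|\le6,\ |\nu|\leq6\}$.
\begin{enumerate}
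\item[(i)] The sets $T$ are disjoint and lie in the interior of $W$. On $T$ we have $\var_0=f_0(x)+q(\nu)$, where $q$ is a positive definite quadratic form and $0$ is the only critical point of $f_0$.
\item[(ii)] There is a path in $A(\var_0)$ from $I_0$ to a structure $I$ that equals the standard structure $i$ on every $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the Hessian at the critical point. By \eqref{levi}, $g=H+I_0^*H$ is an $I_0$-invariant inner product. Write $H=g(S\cdot,\cdot)$. Then $S+I_0^{-1}SI_0=1$, so $I_0$ maps the eigenspace of $S$ for $t$ onto the one for $1-t$. Let $E$ be the sum of the eigenspaces with $t\leq0$, and $E'$ the sum of those with $0<t<1$. The tangent space is the $H$-orthogonal sum $E\oplus I_0E\oplus E'$, the space $E'$ is complex, and $H>0$ on $I_0E\oplus E'$.

Choose coordinates with $I_0(0)=i$, $E=\rr^k$ and $E'=\cc^{n-k}$. The Morse lemma in $\nu$, with parameter $x$, brings $\var_0$ to the required form by a change of coordinates tangent to the identity. Let $\beta_\e$ be an ordinary cut-off at scale $\e$ around $0$. The structures $j(I_0+s\beta_\e(i-I_0))$ are $O(\e)$-close to $I_0$ and bounded in $C^1$. Since $d\var_0=O(\e)$ on the support of $\beta_\e$, they lie in $A(\var_0)$ for small $\e$, by \eqref{levi}. Finally, dilate the coordinates.
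\end{proof}

We treat all critical points at once. Thus $T$ and the discs $\Delta_\rho=\{|x|\leq\rho,\ \nu=0\}$ denote disjoint unions, and $\Delta=\Delta_6$. When $k=0$ the disc is a point, and conditions on $|x|>0$ are void.

Fix a cut-off $a(x)$ equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. Fix $\delta>0$ with
\begin{equation}\label{delta}
3\delta|\nabla a|<|\nabla f_0|\quad\text{for }1\leq|x|\leq6.
\end{equation}
Let $\beta(\nu)$ be a cut-off equal to $1$ for $|\nu|\leq1$ and to $0$ for $|\nu|\geq2$. For $f$ equal to $f_0$ on $|x|\geq1$, define
$$\var_f=\var_0+\beta(\nu)(f-f_0)(x).$$
Choose $c^*$ with $\max_T\var_0<c^*<\max_W\var_0$. Among these $f$, fix a neighborhood $\mathcal U$ of $f_0$ so small that for $f\in\mathcal U$:
\begin{enumerate}
\item[(a)] $|f-f_0|<\delta$, and $\var_f<c^*$ on $T$;
\item[(b)] the path of Lemma~\ref{chart}(ii) lies in $A(\var_f)$;
\item[(c)] $\nu\cdot\pd_\nu\var_f>0$ on $T\setminus\Delta$.
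\end{enumerate}
All critical points of $\var_f$ then lie in $\Delta$ and satisfy $|x|<1$.

\begin{lemma}\label{normal}
For $\var\in\FF$ near $\var_0$ there are $d\in\DD$, $f\in\mathcal U$ and a reparametrization $\alpha$, depending continuously on $\var$, such that $\alpha\circ\var\circ d=\var_f$. For $\var=\var_0$ we have $d=\mathrm{id}$ and $f=f_0$.
\end{lemma}

\begin{proof}
Solve $\pd_\nu\var=0$ for $\nu$ and apply the Morse lemma in $\nu$. After a cut-off, this gives $d'$ near the identity with $\var\circ d'=\tilde f(x)+q(\nu)$ for $|x|,|\nu|\leq1$. Let $f$ be obtained by cutting off $\tilde f-f_0$ between $|x|=1/2$ and $|x|=1$. Choose $\alpha$ near the identity, equal to it on $(-\infty,c^*]$, with $\alpha(\max\var)=\max\var_0$. The functions $\alpha\circ\var\circ d'$ and $\var_f$ are close to $\var_0$. They agree on $\pd W$ and on $\{|x|\leq1/2,\ |\nu|\leq1\}$. Apply Lemma~\ref{moser} to the segment between them.
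\end{proof}

The following proposition is the core of the paper. Note that $\mathcal U$ has been chosen before the paths $\gamma_v$ are given.

\begin{prop}\label{transport}
Let $f_{v,r}\in\mathcal U$ for $v$ in a cube and $r\in[0,1]$. Put $\var_{v,r}=\var_{f_{v,r}}$, and $\var_{v,r}=\var_{v,0}$ for $r<0$. Let $\gamma_v$ be a family of paths in $A(\var_{v,0})$ ending at $I$. Then for $r\in[-1,1]$ there are $h_{v,r}\in\DD$ and paths $\gamma_{v,r}$ in $A(\var_{v,r})$ from $h_{v,r}^*\gamma_v(0)$ to $I$, with $h_{v,-1}=\mathrm{id}$ and $\gamma_{v,-1}=\gamma_v$.
\end{prop}

It will be proved in the next two sections. We first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{almost}]
The map is a microfibration. Indeed, if the endpoint moves along $(I_r,\var_r)$, keep $h$ and replace $\gamma(t)$ by $j\bigl(\gamma(t)+t(I_r-\gamma(1))\bigr)$.

Let $(I',\var)$ be near $(I_0,\var_0)$, and let $d,f$ be given by Lemma~\ref{normal}. The short path from $d^*I'$ to $I_0$, followed by the path in (b), is a path $p$ in $A(\var_f)$ that depends continuously on $(I',\var)$. Pulling back by $d$ and appending $p$ turns paths in $A(\var)$ ending at $I'$ into paths in $A(\var_f)$ ending at $I$. The reverse operation is inverse to this one up to vertical homotopy. So Proposition~\ref{transport} verifies the hypothesis of Lemma~\ref{lift} over a neighborhood of $(I_0,\var_0)$.
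\end{proof}

\section{Freezing the complex structure along totally real discs}

In this section $\var=\var_{v,0}$, $f=f_{v,0}$, and $Z$ is the critical set of this family. We write $\gamma_t$ for $\gamma_v(t)$. After a homotopy with fixed endpoints, $\gamma_t$ is smooth in $t$ and equals $I$ for $t$ near $1$.

An \emph{admissible change} replaces $\gamma_t$ by $g_{t,1}^*\gamma_t$. Here $g_{t,s}$, $0\le s\leq1$, is an isotopy starting at the identity, depending smoothly on $t$ and constant for $t$ near $1$, such that $g_{t,s}^*\gamma_t\in A(\var)$. Such changes are allowed in Proposition~\ref{transport}, where they take place during negative times $r$.

\begin{prop}\label{freeze}
After finitely many admissible changes, $\gamma_t=i$ at all points of $\Delta_4$, for all $t$.
\end{prop}

We first need a way to modify a structure near $Z$. Gradients and Hessians are taken in the coordinates on $T$.

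\begin{lemma}\label{slow}
Let $\gamma\in A(\var)$ be a family, and let $H$ be the Hessian of $\var$. Let $B(z,s)$, $0\leq s\leq1$, be a matrix function defined near $Z$, with $B(z,0)=0$. Suppose that on $Z$ the matrix $P=1+BH$ is invertible, and that $H+(P^{-1}\gamma P)^*H$ is positive definite. Then for small $\e$,
$$g_s(z)=z+B\bigl(z,s\chi_\e(|\nabla\var|)\bigr)\nabla\var(z)$$
is an isotopy of $W$ with $g_s^*\gamma\in A(\var)$.
\end{lemma}

\begin{proof}
The map $g_s$ is the identity outside $\{|\nabla\var|\leq\e\}$, and this set shrinks to $Z$ as $\e\to0$. On it, \eqref{log} gives
$$g_s-\mathrm{id}=O(\e),\qquad dg_s=P+o(1),\qquad |\nabla\var|\,|\nabla^2g_s|=o(1).$$
So the $g_s$ are local diffeomorphisms, hence covering maps. They are diffeomorphisms because $g_0=\mathrm{id}$. Moreover $g_s^*\gamma=P^{-1}\gamma P+o(1)$ and $|\nabla\var|\,|\nabla(g_s^*\gamma)|=o(1)$. Now use \eqref{levi}.
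\end{proof}

\begin{proof}[Proof of Proposition~\ref{freeze}]
\emph{Step 1: $\gamma_t=i$ on $Z$.}
Near $Z$ the form $H+\gamma_t^*H$ is positive definite, so $\ker H$ is totally real for $\gamma_t$. It follows that $B\mapsto[\gamma_t,BH]$ maps onto the $\gamma_t$-antilinear endomorphisms. Indeed, an antilinear $S$ equals $[\gamma_t,S_0]$ for $S_0=-\gamma_tS/2$. Adding a complex linear map to $S_0$, we can make it vanish on $\ker H$, and then it has the form $BH$.

Using a smooth right inverse, choose $B_t$ with $[\gamma_t,B_tH]=\dot\gamma_t$, and with $B_t=0$ for $t$ near $1$. For $\tau\in[t,1]$ solve
$$\pd_\tau P=PB_\tau H,\qquad P|_{\tau=t}=1.$$
Then $P^{-1}\gamma_tP=\gamma_\tau$, since both sides solve the same linear equation with the same initial value. Also $P=1+BH$ with $B=\int_t^\tau PB_{\tau'}\,d\tau'$. Apply Lemma~\ref{slow} with $\tau=t+s(1-t)$. The new structure equals $\gamma_1=i$ on $Z$.

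\smallskip
\emph{Step 2: $\gamma_t=i$ along $\Delta$ near $Z$.}
With $\gamma=\gamma_t(x,0)$, define a real linear map $P(x)$ by
$$P(x)(\xi+iy,w)=\xi+\gamma y+\tfrac12(w-\gamma iw),\qquad \xi,y\in\rr^k.$$
Then $Pi=\gamma P$, and $P=1$ wherever $\gamma=i$. Near $\Delta$, the vector $\nu$ is a linear function of $\pd_\nu\var$. So $s(P(x)-1)\nu=B\nabla\var$ for a matrix $B$ that vanishes on $Z$. Lemma~\ref{slow} gives an admissible change that fixes $\Delta$ and has differential $P$ along $\Delta$ near $Z$.

\smallskip
\emph{Step 3: the level sets of $f$ become isotropic.}
Put $\lambda_t=\lambda(\gamma_t,\var)$. Off $Z$, the spaces $\xi_t=\ker d\var\cap\ker\lambda_t$ are contact structures on the level sets of $\var$. Following Gray \cite{Gr}, define $Y_t\in\xi_t$ by
$$(\iota_{Y_t}d\lambda_t+\dot\lambda_t)|_{\xi_t}=0.$$
By \eqref{pc}, $d\lambda_t|_{\xi_t}$ has a uniformly bounded inverse. Hence $|Y_t|\leq C|d\var|$. Along trajectories $|d\var|$ therefore changes by a bounded factor, and the flow $G_t$ with $G_1=\mathrm{id}$ exists off $Z$ for all $t$. It preserves $\var$ and maps $\xi_1$ to $\xi_t$.

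By Step 2, $Y_t=0$ along $\Delta$ near $Z$. The trajectories of the other points of $\Delta$ stay away from $Z$. So we can cut off $Y_t$ near $Z$ without changing the motion of $\Delta$. We obtain diffeomorphisms $g_t$ of $W$ that preserve $\var$, and $g_{t,s}=g_{1-s(1-t)}$ is an admissible change. Since $\lambda_1$ vanishes on $T\Delta$, after this change
$$\lambda_t|_{T\Delta}=\theta\,df$$
for a smooth function $\theta$ on $\Delta$. Near $Z$, and for $t$ near $1$, we still have $\gamma_t=i$ along $\Delta$, and hence $\theta=0$.

\smallskip
\emph{Step 4: removing $\theta$.}
The disc $\Delta$ is totally real for $\gamma=\gamma_t$. To see this off $Z$, let $X$ and $\gamma X$ be tangent to $\Delta$. Then
$$df(X)=\lambda_t(\gamma X)=\theta\,df(\gamma X)=-\theta^2df(X).$$
So $X$ and $\gamma X$ are tangent to a level set of $f$, on which $\lambda_t$ vanishes. Hence $\pd\var(X)=0$ and $\LL\var(X)=0$, which forces $X=0$.

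The complex complements to $T\Delta\oplus\gamma T\Delta$ inside $\ker\pd\var$ form an affine space, which is non-empty off $Z$. By a partition of unity, choose a field of them that equals $\cc^{n-k}$ near $Z$ and for $t$ near $1$. Transport the standard frame in $t$ from $t=1$ to get a complex frame $N(x)$. The map
$$\Theta_t(x+iy,w)=x+\gamma(x,0)y+N(x)w$$
is a chart near $\Delta$. It is the identity near $Z$ and for $t$ near $1$. In this chart $\gamma=i+O(|\nu|)$ and
$$\var=f(x)-\theta\ell+O(|\nu|^2),\qquad \ell=\nabla f(x)\cdot y.$$

Let $\tilde\theta$ be $\theta$ times a cut-off that equals $1$ on $\Delta_5$ and vanishes near $\pd\Delta$. Let $\beta_1\geq0$ be a function of $x$ and the parameters that equals $1$ on the support of $\tilde\theta$. We take it to vanish near $Z$, near $\pd\Delta$, and for $t$ near $1$. Choose $K$ so large that $u=\tilde\theta\ell+K\beta_1|\nu|^2$ satisfies $\LL u\geq0$ along $\Delta$. Put
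$$\varrho=(\ell^2+|\nu|^4)^{1/2},\qquad \var_s=\var+s\chi_\e(\varrho)u,\quad 0\leq s\leq1.$$
We claim that for small $\e$, each $\var_s$ is pseudoconvex and has no new critical points.

It suffices to work over the support of $\beta_1$, where $|\nabla f|$ is bounded below, and on $0<\varrho\leq\e$. On $\Delta$ itself the computation below applies without the terms containing derivatives of $\chi_\e$. We have $|\nu|\leq\sqrt\varrho$ and $|u|\leq C\varrho$. For a unit vector $X=(X',X'')\in\cc^k\times\cc^{n-k}$, put $\zeta=\nabla f\cdot X'$. Then
\begin{align*}
\pd\ell(X)&=-i\zeta+O(\sqrt\varrho),& \pd\var(X)&=(1+i\theta)\zeta+O(\sqrt\varrho),\\
\pd u(X)&=-i\tilde\theta\zeta+O(\sqrt\varrho),& \pd\varrho(X)&=O(|\zeta|+\sqrt\varrho).
\end{align*}
With \eqref{log}, this gives
$$\pd\var_s(X)=\bigl(1+i(\theta-s\chi_\e\tilde\theta)\bigr)\zeta+O\bigl(|\zeta|/|\log\e|+\sqrt\varrho\bigr).$$
The coefficient of $\zeta$ has modulus at least $1$. Taking $X=\nabla f/|\nabla f|$ shows that $d\var_s\ne0$.

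Now suppose $\pd\var_s(X)=0$. Then $\zeta=O(\sqrt\varrho)$, so $\pd\ell,\pd\var,\pd u,\pd\varrho$ are all $O(\sqrt\varrho)$ on $X$. Applying $\LL$ to $\varrho^2=\ell^2+|\nu|^4$ yields $\LL\varrho(X)=O(1)$. By \eqref{log} and the product rule,
$$\LL\var_s(X)=\LL\var(X)+s\chi_\e\LL u(X)+O(1/|\log\e|).$$
The first term is at least $c-o(1)$ by \eqref{pc}, and the second is at least $-o(1)$. This proves the claim.

Lemma~\ref{moser} gives $e_s$ with $\var_s\circ e_s=\var$. It fixes $\Delta$, and it is the identity near $Z$ and for $t$ near $1$. This is an admissible change. After it, the charts $\Theta_t'=e_1^{-1}\circ\Theta_t$ satisfy
$$\Theta_t'^*\gamma_t=i\ \text{ along }\Delta,\qquad \var\circ\Theta_t'=f+O(|\nu|^2)\ \text{ for }|x|\leq5.$$

\smallskip
\emph{Step 5: conclusion.}
The vector field $V_t=\pd_t\Theta_t'\circ(\Theta_t')^{-1}$ vanishes on $\Delta$, near $Z$, and for $t$ near $1$. Near $\Delta_4$ it satisfies $d\var(V_t)=O(|\nu|^2)$. Subtract $d\var(V_t)\nabla\var/|\nabla\var|^2$ from it, and cut off the result outside a neighborhood of $\Delta_4$. This does not change its $1$-jet along $\Delta_4$. The flow $g_t$ with $g_1=\mathrm{id}$ thus preserves $\var$ and has the same $1$-jet as $\Theta_t'$ along $\Delta_4$. As in Step 3 it defines an admissible change, and $g_t^*\gamma_t=i$ along $\Delta_4$.
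\end{proof}

\section{Thin bumps for variable exhaustions}

We now lower the function by a definite amount inside a very thin tube around the discs. Its sublevel sets acquire thin bumps, and inside them the function can be changed freely. The following lemma is a version of Eliashberg's construction of pseudoconvex surroundings \cite{El}, \cite{CE}. We prove the form that we need.

\begin{lemma}\label{shape}
Let $\gamma$ be a family of structures equal to $i$ along $\Delta_4$. Let $F=f(x)+O(|\nu|^2)$ be a family of functions with $\LL F(X)\geq c_0|X|^2$ near $\Delta_4$. Let $\Lambda>0$. For every small $\sigma_1>0$ there are $\sigma_0\in(0,\sigma_1/2)$ and a smooth non-increasing function $\kappa$ on $(0,\infty)$ such that:
\begin{enumerate}
\item[(i)] $\kappa=0$ on $[\sigma_1,\infty)$, $\kappa(\sigma_1/2)>0$, and $\kappa(\sigma_0)\geq\Lambda$;
\item[(ii)] $F-\kappa(|\nu|)$ is pseudoconvex on $\{|x|\leq4,\ 0<|\nu|\leq\sigma_1\}$;
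\item[(iii)] for $|\nu|\geq\sigma_1/2$, we have $\kappa,|\kappa'|\leq\sigma_1$ and $\LL(-\kappa(|\nu|))(X)\geq-\frac12c_0|X|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma=|\nu|$, $e=\nu/\sigma$ and $m=-\kappa'\geq0$. For a unit vector $X$, let $S=\pd\sigma(X)$ and $R=|X-\langle X,e\rangle e|$, with the standard Hermitian product. The constants below do not depend on $\kappa$ or $\sigma_1$. Since $\gamma=i+O(\sigma)$, we have $S=\langle X,e\rangle+O(\sigma)$ and $\LL(\sigma^2)(X)\geq2-C\sigma$. Hence
\begin{equation}\label{sig}
\LL\sigma(X)\geq R^2/\sigma-C,\qquad |S|\leq2,\qquad 1\leq2(|S|+R).
\end{equation}
The $\cc^k$-component of $e$ is purely imaginary. Therefore
$$\pd F(X)=\nabla f\cdot X'+O(\sigma)=i\vartheta S+O(R+\sigma),$$
where $\vartheta=\nabla f\cdot y/\sigma$ is real.

Suppose $\pd(F-\kappa)(X)=0$. Then $(m+i\vartheta)S=O(R+\sigma)$, so $m|S|\leq C(R+\sigma)$. By the last inequality in \eqref{sig}, there is $C_1$ with
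\begin{equation}\label{mS}
m|S|\leq C_1R\quad\text{whenever } m\geq C_1\sigma.
\end{equation}
On the other hand,
$$\LL(F-\kappa)(X)\geq c_0-Cm+mR^2/\sigma+m'|S|^2.$$
If $Cm>c_0/2$, then \eqref{sig} and \eqref{mS} bound $R$ from below, so $Cm\leq mR^2/(2\sigma)$ for small $\sigma_1$. In all cases, then,
$$\LL(F-\kappa)(X)\geq c_0/2+mR^2/(2\sigma)+m'|S|^2.$$
Let $c_1=\min\{1,c_0/16,1/(2C_1^2)\}$. The right side is positive if
\begin{equation}\label{ode}
-m'\leq c_1,\qquad\text{or if}\qquad m\geq C_1\sigma\ \text{ and }-m'\leq c_1m^3/\sigma.
\end{equation}

We construct a non-increasing $m$ satisfying \eqref{ode}. Put
$$m_1=c_1\sigma_1/4,\quad \sigma_2=\min\{\sigma_1/4,m_1/C_1\},\quad \sigma_3=\sigma_2\exp(-1/(c_1m_1^2)).$$
Let $m=0$ for $\sigma\geq\sigma_1$ and $m=m_1$ on $[\sigma_2,\sigma_1/2]$, with $-m'\leq c_1$ in between. Given $M>m_1$, let $m=M$ on $(0,\sigma_3]$. On $[\sigma_3,\sigma_2]$, let $m^{-2}$ increase from $M^{-2}$ to $m_1^{-2}$, with derivative at most $2c_1$ with respect to $\log\sigma$. This is possible by the choice of $\sigma_3$, and it is the second condition in \eqref{ode}.

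Set $\kappa(\sigma)=\int_\sigma^{\sigma_1}m$ and $\sigma_0=\sigma_3/2$. Since $\sigma_3$ is independent of $M$, we get $\kappa(\sigma_0)\geq M\sigma_0\geq\Lambda$ for large $M$. Finally, for $\sigma\geq\sigma_1/2$, \eqref{sig} gives $\LL(-\kappa)(X)\geq-Cm_1-4c_1$, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{transport}]
Suppress $v$, and write $f_r$, $\var_r$ for the given families, with $f$, $\var$ their values at $r=0$. By Proposition~\ref{freeze} we may assume $\gamma_t=i$ along $\Delta_4$. We construct functions $\psi_r$ that are pseudoconvex for all $\gamma_t$ simultaneously.

Choose $K$ so large that $f+q+K|\nu|^2$ and all $f_r-3\delta a+q+K|\nu|^2$ are $\gamma_t$-convex along $\Delta_4$. Let $\beta_2(x)$ be a cut-off equal to $1$ for $|x|\leq4$ and to $0$ for $|x|\geq5$. Put
$$F=\var+K\beta_2(x)\chi_\e(|\nu|)|\nu|^2.$$
By \eqref{log}, the added term is $o(1)$ in $C^1$, its Levi form is at least $-o(1)$, and its radial derivative is at least $-o(1)|\nu|^2$. Fix $\e$ so small that $F$ is pseudoconvex for all $\gamma_t$, $F<c^*$ on $T$, and $\nu\cdot\pd_\nu F>0$ on $T\setminus\Delta$.

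Apply Lemma~\ref{shape} with $\Lambda=7\delta$ and with $\sigma_1<\e^2$ small. Put
$$\eta_0=\tfrac12\kappa(\sigma_1/2)\leq\delta,\qquad b_r=\eta_0+3\delta a-(f_r-f).$$
By (a), $\eta_0\leq b_r\leq6\delta$. By the choice of $K$, the function $F-b_r$ is convex on $\{|x|\leq4,\ |\nu|\leq\sigma_1\}$. Let $a_1(x)$ be a cut-off equal to $1$ for $|x|\leq3$ and to $0$ for $|x|\geq4$. For small $\eta\leq\eta_0$, define
$$\psi_r=F+a_1(x)\,M_\eta\bigl(-\kappa(|\nu|),-b_r(x)\bigr).$$
The maximum equals $0$ for $|\nu|\geq\sigma_1$ and $-b_r$ for $|\nu|\leq\sigma_0$. So $\psi_r$ is a smooth function in $\FF$.

We check pseudoconvexity on $|\nu|\leq\sigma_1$. For $|x|\leq3$ we have $\psi_r=M_\eta(F-\kappa,F-b_r)$, and Lemma~\ref{max} applies on $\sigma_0\leq|\nu|\leq\sigma_1$. For $3\le|x|\leq4$ we have $b_r=\eta_0$. There the maximum is a convex function of $-\kappa$ with slope in $[0,1]$, and it is constant for $|\nu|\leq\sigma_1/2$. By Lemma~\ref{shape}(iii), it is $O(\sigma_1)$ in $C^1$ and its Levi form is at least $-c_0/2$. So $\psi_r$ is convex there if $\sigma_1$ is small.

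Next we compare $\psi_r$ with $\var_r$. They agree outside $T$, and both have positive radial derivative on $T\setminus\Delta$. Along $\Delta$ both have vanishing $\nu$-gradient and positive definite $\nu$-Hessian, and
$$\var_r|_\Delta=f_r,\qquad\psi_r|_\Delta=f_r-3\delta a-\eta_0a_1.$$
If $\sigma_1$ is small, then \eqref{delta} shows that every convex combination of $d\var_r$ and $d\psi_r$ vanishes exactly at the critical points of $\var_r$.

Choose an increasing diffeomorphism $\alpha$ of $\rr$ that fixes $\max\var$ and equals $t-3\delta-\eta_0$ for $t\leq c^*$. For large $C$, put $\alpha_s(t)=(1-s)e^{Ct}+se^{C\alpha(t)}$ and
$$\psi_{r,s}=\alpha_s^{-1}\bigl((1-s)e^{C\var_r}+se^{C\psi_r}\bigr),\qquad0\leq s\leq1.$$
These functions have the same critical points and the same boundary value as $\var_r$. Near the critical set they equal $f_r+O(|\nu|^2)$, with positive definite $\nu$-Hessian. So $\pd_s\psi_{r,s}$ vanishes on $\Delta$ there, and by Hadamard's lemma it is a smooth combination of the $\nu$-derivatives of $\psi_{r,s}$. Lemma~\ref{moser} gives $e_{r,s}\in\DD$ with $e_{r,0}=\mathrm{id}$ and $\psi_{r,s}\circ e_{r,s}=\var_r$.

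A convex combination of convex functions is convex. Hence $\psi_{r,s}$ is $\gamma_t$-pseudoconvex, that is, $e_{r,s}^*\gamma_t\in A(\var_r)$, in each of the three cases
$$s=1,\qquad t=1,\qquad r=0.$$
In the case $t=1$ we have used (b).

For $r\in[0,1]$, take $h_r=e_{r,1}$. As path, take $t\mapsto e_{r,1}^*\gamma_t$ followed by $s\mapsto e_{r,1-s}^*I$. By the first two cases it lies in $A(\var_r)$. At $r=0$, the third case allows us to replace $e_{0,s}$ by $e_{0,\tau s}$ and let $\tau$ decrease to $0$. This joins the pair just constructed to $(\mathrm{id},\gamma)$, and supplies the remaining negative times.
\end{proof}

Theorem~\ref{almost} is now proved. For the corollary we use Tougeron's theorem \cite{To} that germs with a critical point of infinite Milnor number form a set of infinite codimension. By transversality, a generic finite-dimensional family of functions thus lies in the open set $\FF_0\subset\FF$ of functions whose critical points have finite Milnor number. Such critical points are isolated.

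\begin{proof}[Proof of Corollary~\ref{inv}]
For an invariant set $\mathcal G\subset\FF_0$, let $\mathcal A_{\mathcal G}$ and $\mathcal Q_{\mathcal G}$ be the parts of $\mathcal A$ and $\mathcal Q_J$ over $\mathcal G$. Let $C(J,\mathcal G)$ be the space of $J$-pseudoconvex functions in $\mathcal G$. The reparametrizations $(e^{st}-1)/s$ show that it is weakly equivalent to its subspace of $J$-convex functions. The $J$-convex functions in $\FF$ form a convex set. So if $J$ admits one, $C(J,\FF_0)$ is weakly contractible by genericity.

Contracting the path and replacing $\var$ by $\var\circ h^{-1}$ gives $\mathcal Q_{\mathcal G}\simeq\DD\times C(J,\mathcal G)$, compatibly with inclusions. So the homotopy fiber of $\mathcal Q_{\mathcal G}\to\mathcal Q_{\FF_0}$ is $C(J,\mathcal G)$. By Theorem~\ref{almost}, it is also the homotopy fiber of $\mathcal A_{\mathcal G}\to\mathcal A_{\FF_0}$ over $(J,\var)$, for any $J$-convex $\var\in\FF_0$. This depends only on the path component of $(J,\var)$. Finally, a partition of unity in $t$ and a generic perturbation lift $J_t$ to a path in $\mathcal A_{\FF_0}$.
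\end{proof}

\section{Lifting variable Weinstein structures}

It remains to pass from Weinstein structures to almost complex structures in families. In this section all functions are generalized Morse.

A $2$-form $\omega$ \emph{tames} an endomorphism $T$ if $\omega(X,TX)>0$ for all $X\neq0$. Put $\lambda(T,\var)=-d\var\circ T$, and call $T$ \emph{adapted} to $(\omega,\var)$ if $d\lambda(T,\var)=\omega$ and $\omega$ tames $T$. Then $\lambda(T,\var)\in\WW(\var)$, because $d\var(V)=\omega(T^{-1}V,V)$ and $|V|$ is comparable to $|d\var|$. This is equivalent to the notion of gradient-like vector field in \cite{Ci}. For fixed $(\omega,\var)$, the adapted $T$ form a convex set, and so do the $\lambda\in\WW(\var)$ with $d\lambda=\omega$.

Let $(\lambda,\var)\in\WW$ and $\omega=d\lambda$. Off the critical set, $\xi=\ker\lambda\cap\ker d\var$ is $\omega$-symplectic of codimension two, since $d\var(V)>0$. There is then an $\omega$-compatible complex structure $I_*$ preserving $\xi$, with $\lambda(I_*,\var)=\lambda$. On $\xi$ it is obtained from a fixed metric by polar decomposition. On $\xi^\omega$ it is determined by $d\var\circ I_*=-\lambda$ and $\lambda\circ I_*=d\var$. It depends continuously on $(\lambda,\var)$, and its construction uses only that $d\var(V)>0$.

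For a single structure, the next lemma is \cite[Lemma~2(b)]{Ci}.

\begin{lemma}\label{section}
Let $(\lambda_0,\var_0)\in\WW$. For exact $\omega$ near $\omega_0=d\lambda_0$ and $\var$ near $\var_0$, there is $T$ adapted to $(\omega,\var)$ and depending continuously on this pair, with $\lambda(T,\var)=\lambda_0$ at $(\omega_0,\var_0)$.
\end{lemma}

\begin{proof}
Hodge theory gives a primitive $\lambda$ of $\omega$, continuous in $\omega$ and equal to $\lambda_0$ at $\omega_0$. At a critical point $p$ of $\var_0$, choose coordinates $(x,y)\in\rr\times\rr^{2n-1}$ in which the Hessian has no mixed terms and is nondegenerate in $y$. For $\var$ near $\var_0$, the functions $x$ and $Y=\pd_y\var$ are coordinates near $p$. Let $\Gamma=\{Y=0\}$ and $g(x)=\pd_x\var|_\Gamma$.

For $\var_0$, the function $g=g_0$ vanishes at $0$ to order one or two. By \eqref{lyap}, $|\lambda_0|\leq C|d\var_0|$. Hence $\lambda_0=g_0\beta$ along the curve $\Gamma$ of $\var_0$, for a smooth covector $\beta(x)$. For general $(\omega,\var)$, write
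$$g\beta-\lambda=u_0(x)\,dx+\sum u_l(x)\,dY_l\quad\text{along }\Gamma.$$
Add to $\lambda$ the differential of $\int_0^xu_0+\sum u_lY_l$, cut off outside a fixed neighborhood of $p$. This correction vanishes at $(\omega_0,\var_0)$. Now $\lambda=g\beta$ along $\Gamma$ near $p$. Hadamard's lemma gives $\lambda=(\pd_x\var)\beta+\sum Y_l\beta_l$, that is, $\lambda=-d\var\circ T$ near $p$, with $T$ continuous in $(\omega,\var)$.

We show that $\omega_0$ tames $T$ at $p$ when $(\omega,\var)=(\omega_0,\var_0)$. For a covector $\zeta$, define $V_\zeta$ by $\iota_{V_\zeta}\omega_0=-\zeta\circ T$. By \eqref{lyap}, $\zeta(V_\zeta)\geq c|\zeta|^2$ for $\zeta=d\var_0(z)$. Along the curve $Y=g_0(x)b$, with $b\in\rr^{2n-1}$ arbitrary, $d\var_0/g_0$ tends to $(1,b)$ as $x\to0$. So the inequality holds for all $\zeta$ at $p$. Thus $\zeta\mapsto V_\zeta$ and $T$ are invertible at $p$, and $\omega_0(T^{-1}V_\zeta,V_\zeta)=\zeta(V_\zeta)>0$ for $\zeta\neq0$.

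Taming persists on a fixed neighborhood of $p$ for nearby $(\omega,\var)$. Away from the critical points, $d\var(V)>0$ also persists, and we take $T=I_*$. Patch by a partition of unity on $W$.
\end{proof}

Let $\mathcal B=\{(d\lambda,\var)\colon(\lambda,\var)\in\WW\}$. By the lemma, $\mathcal B$ is open in the space of pairs with $\omega$ exact. The map $\WW\to\mathcal B$ has convex fibers and a local section through every point.

\begin{lemma}\label{ext}
Let $Y$ be a compact metric space and $Y_0\subset Y$ a closed subset. Given a map $Y\to\mathcal B$, every lift $\lambda_y$ to $\WW$ over $Y_0$ extends over $Y$.
\end{lemma}

\begin{proof}
Metrize the space of $1$-forms so that balls are convex. For $y\notin Y_0$, let $m(y)$ be the infimum of $\dist(y,y')+\dist(\lambda,\lambda_{y'})$, over $y'\in Y_0$ and $\lambda$ in the fiber at $y$. The local sections show that $m(y)\to0$ as $y$ approaches $Y_0$. Put $\rho=\dist(y,Y_0)$, and choose $y',\lambda$ for which the sum is less than $m(y)+\rho$. Take a local lift through $\lambda$ that stays within $\rho$ of $\lambda$, on a ball about $y$ of radius less than $\rho/2$. Patch these lifts by a partition of unity on $Y\setminus Y_0$. The result tends to the given lift at $Y_0$.
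\end{proof}

A non-parametric version of the following lemma can be found in \cite{Gi}.

\begin{lemma}\label{newton}
Let $(\lambda_y,\var_y)\in\WW$ be a family over a cube. Suppose that for $y$ near a closed set $Y_0$ we have $\lambda_y=\lambda(I_y,\var_y)$, where $\var_y$ is $I_y$-convex. Then $I_y|_{Y_0}$ extends to a family of structures for which $\var_y$ is convex, such that $\lambda_y$ and $\lambda(I_y,\var_y)$ are joined by a family of paths in $\WW(\var_y)$ that are constant over $Y_0$.
\end{lemma}

\begin{proof}
Lemma~\ref{section} and a partition of unity give $T_y$ adapted to $(d\lambda_y,\var_y)$, with $T_y=I_y$ near $Y_0$. After a linear homotopy we may assume $\lambda=\lambda(T,\var)$.

We first make $T$ a complex structure near the critical set. For a symmetric form $H$, put
$$\omega_{H,T}(X,X')=H(TX,X')-H(X,TX').$$
Call $(H,T)$ \emph{positive} if $\omega_{H,T}$ tames $T$. If $H$ is the Hessian of $\var$ for a fixed torsion-free connection, then
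\begin{equation}\label{omega}
d\lambda(T,\var)=\omega_{H,T}+O(|d\var|\,|\nabla T|).
\end{equation}
So $(H,T)$ is positive near the critical set.

Let $(H,T)$ be any positive pair. Then $T$ has no real eigenvalues. For $T'=-T^{-1}$ we have $\omega_{H,T'}=\omega_{H,T}(T^{-1}\cdot,T^{-1}\cdot)$. Each of the two forms tames both $T$ and $T'$. By linearity, the pair stays positive along the segment from $T$ to $(T-T^{-1})/2$. The iterates of $\zeta\mapsto(\zeta-\zeta^{-1})/2$ converge to $\pm i$ locally uniformly on the two half-planes. So the iterates of $T\mapsto(T-T^{-1})/2$ converge to $j(T)$, uniformly on compact families. The pair $(H,j(T))$ is positive as well: apply the weak inequality obtained in the limit to $H$ minus a small multiple of a metric.

Follow a fixed large number of these segments, and then the segment to $j(T)$. This gives a smooth path $T_s$ of positive pairs from $T$ to $j(T)$, which is constant where $T^2=-1$. Replace $T$ by $T_{s\chi_\e(|d\var|)}$, $0\leq s\leq1$. By \eqref{log} and \eqref{omega}, for small $\e$ each of these is tamed by the differential of its own $1$-form. We may therefore assume that $T^2=-1$ near the critical set and near $Y_0\times W$.

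Finally we change $T$ without changing $\lambda$. Off the critical set, the formula $I=I_*(1-S)(1+S)^{-1}$ is a bijection between $I_*$-antilinear maps $S$ of norm less than $1$ and complex structures tamed by $d\lambda$; see \cite{Au}. Here $\lambda(I,\var)=\lambda$ if and only if the image of $S$ lies in $\xi$. Where $T^2=-1$, let $S$ correspond to $T$. Multiply $S$ by a cut-off that is supported there and equals $1$ near the critical set and near $Y_0\times W$. The corresponding structure $I$, extended by $T$ over the critical set, has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We verify the hypotheses of Lemma~\ref{lift}. Let $(\lambda_r,\var_r)$, $0\leq r\leq1$, be a family of homotopies in $\WW$, and let $(h,\alpha,\var_0,\gamma)$ be a lift at $r=0$.

For small $r$, the function $\alpha\circ\var_r$ is $h^*J$-convex. Put $\lambda_r'=\lambda(h^*J,\alpha\circ\var_r)$ and
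$$\omega_{t,r}=d\bigl(\gamma(t)+(1-t)(\lambda_r'-\lambda_0')+t(\lambda_r-\lambda_0)\bigr).$$
Since $\mathcal B$ is open, $(\omega_{t,r},\var_r)\in\mathcal B$ for small $r$. Lemma~\ref{ext} extends the lifts already given on $r=0$, $t=0$ and $t=1$. So $\mathcal P_J\to\WW$ is a microfibration.

Next, replacing $\var_r$ by $\alpha\circ\var_r$, we may assume $\alpha=\mathrm{id}$. After a vertical homotopy, $\gamma$ is constant near $0$. Extend the family to $r\in[-1,0]$ by $\lambda_r=\gamma(1+r)$ and $\var_r=\var_0$. Lemma~\ref{newton} gives structures $I_r$ for which $\var_r$ is convex, with $I_{-1}=h^*J$. It also gives paths $p_r$ in $\WW(\var_r)$ from $\lambda(I_r,\var_r)$ to $\lambda_r$, with $p_{-1}$ constant. Thus $\gamma$ is homotopic with fixed endpoints to the path $\lambda(I_r,\var_0)$, $-1\leq r\leq0$, followed by $p_0$.

By Theorem~\ref{almost}, for $r\in[0,1]$ there are $h_r\in\DD$ and paths $\gamma_r$ in $A(\var_r)$ from $h_r^*J$ to $I_r$, with $h_0=h$ and $\gamma_0(t)=I_{t-1}$. Let $\alpha^s(t)=(e^{st}-1)/s$ and $\alpha^0=\mathrm{id}$. Choose $C$ so that $\alpha^C\circ\var_r$ is $\gamma_r(t)$-convex for all parameters. Let $\Gamma_r$ be the concatenation of the three paths
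$$\lambda(\gamma_r(t),\alpha^C\circ\var_r)\ \ (0\leq t\leq1),\qquad \lambda(I_r,\alpha^s\circ\var_r)\ \ (C\geq s\geq0),\qquad p_r.$$
Then $(h_r,\alpha^C,\var_r,\Gamma_r)$ lifts the given homotopy. At $r=0$ the function $\var_0$ is itself convex for every $\gamma_0(t)$, so we can decrease $C$ to $0$. Hence the initial value of this lift is vertically homotopic to $(h,\mathrm{id},\var_0,\gamma)$. Lemma~\ref{lift} completes the proof.
\end{proof}

\end{document}
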